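# The monotone depth of graph connectivity is (½ + o(1)) log² n

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that monotone circuits deciding whether an $n$-vertex graph is connected require depth $\frac12\log^2 n-O(\log n\log\log n)$, and that this is optimal up to the error term. The monotone formula size is $n^{(1/2+o(1))\log n}$. The best previous depth bound was $\Omega(\log^2 n/\log\log n)$, due to Goldmann and Håstad (1998). The same asymptotics hold for directed and undirected $st$-connectivity, which determines the constant in the Karchmer–Wigderson theorem.

The proof carries an elimination-tree counting argument from monotone arithmetic formulas over to Boolean formulas. The method also gives the exact exponents of monotone formula size and circuit size for coloured subgraph isomorphism.

## 1. Introduction

Logarithms are to base 2. Monotone circuits and formulas use AND and OR gates of fan-in two. For a monotone function $f$, let $D(f)$ be its minimum monotone depth, and let $L(f)$ be the minimum number of leaves of a monotone formula for it. Then $\log L(f)\le D(f)$.

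The function $\mathrm{CONN}_n$ has a variable for each pair of vertices in $[n]$ and accepts exactly the connected graphs.

### Previous results

Repeated squaring [Sav] gives depth $(1+o(1))\log^2 n$ for connectivity and for $st$-connectivity. Karchmer and Wigderson [KW] proved an $\Omega(\log^2 n)$ lower bound for undirected $st$-connectivity. Their theorem does not cover $\mathrm{CONN}_n$, whose minimal positive inputs must span all the vertices.

For $\mathrm{CONN}_n$, Yao [Yao] proved the depth bound $\Omega(\log^{3/2}n/\log\log n)$. Goldmann and Håstad [GH] improved it to $\Omega(\log^2 n/\log\log n)$, which corresponds to formula size $n^{\Omega(\log n/\log\log n)}$. They obtained $\Omega(\log^2 n)$ under the additional assumption that the circuit has polynomial size. I know of no later improvement.

To my knowledge, the leading constant was not known even for $st$-connectivity. Potechin's switching-network bound [Pot], for example, gives the constant $1/16$ in the directed case. The usual hard instances have $k$ layers of $n/k$ vertices, and they cannot give more than $1/4$: repeated squaring solves them in depth $\log k\cdot\log(n/k)+O(\log n)$.

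### New results

**Theorem 1.** Let $f$ be connectivity, strong connectivity, undirected $st$-connectivity or directed $st$-connectivity on $n$ vertices. Then
$$\tfrac12\log^2 n-O(\log n\log\log n)\ \le\ \log L(f)\ \le\ D(f)\ \le\ \tfrac12\log^2 n+O(\log n\log\log n).$$

The lower bound holds on average. For $y\in\{0,1\}^n$, let $G_y$ be the graph that joins $u$ and $v$ exactly when $y_u=y_v$. It is disconnected unless $y$ is constant.

**Theorem 2.** Suppose a monotone formula accepts at least half of the Hamiltonian paths on $[n]$ and rejects $G_y$ for at least half of all $y$. Then it has at least $2^{\frac12\log^2 n-O(\log n\log\log n)}$ leaves.

The method has a second application. For a fixed graph $H$, the input to $\mathrm{SUB}(H)$ is a graph on $V(H)\times[n]$. The function asks whether there is $x\in[n]^{V(H)}$ such that $(u,x_u)$ and $(v,x_v)$ are adjacent for every $uv\in E(H)$.

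Write td for tree-depth and tw for treewidth. It is conjectured that $\mathrm{SUB}(H)$ requires formula size $n^{\Omega(\mathrm{td}(H))}$ and circuit size $n^{\Omega(\mathrm{tw}(H))}$; see [KR]. The monotone bounds stated in the literature are $n^{\tilde\Omega(\mathrm{td}(H)^{1/3})}$ for formulas [KR] and $n^{\Omega(\mathrm{tw}(H)/\log \mathrm{tw}(H))}$ for circuits [LRR, KR]. Lifting theorems [RM, GGKS] give bounds for closely related functions, up to a constant factor in the exponent. We prove the monotone case of both conjectures with the exact exponents.

**Theorem 3.** Let $H$ be a fixed connected graph with at least one edge. Monotone formulas for $\mathrm{SUB}(H)$ require size $n^{\mathrm{td}(H)}/(\log n)^{O_H(1)}$. Monotone circuits require size $n^{\mathrm{tw}(H)+1}/(\log n)^{O_H(1)}$.

These match the standard upper bounds $O(n^{\mathrm{td}(H)})$ and $O(n^{\mathrm{tw}(H)+1})$ up to polylogarithmic factors.

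### The idea and its sources

The starting point is the lower bound of Komarath and Narayanan [KN] for monotone arithmetic formulas, which builds on [KPR]. From the computation of one monomial they extract an elimination tree whose nodes carry bags of vertices. A gate in a formula has a unique path to the root. Consequently one gate fixes the images of all vertices in all bags along a branch. That gate can serve only a few monomials, so there must be many gates.

We follow the same plan. From each accepted Hamiltonian path we extract a leaf of the formula and a sequence of bags that the leaf nearly determines. The bags must contain vertices $a,u_1,\dots,u_m$, with $m\approx\log n$, such that $u_i$ is within distance $2^i$ of $a$ along the path. For a random path this has probability about $\prod_i(2^i/n)\approx 2^{-\frac12\log^2 n}$.

There are two obstacles.

First, the cut-and-paste argument of [KN] fails for Boolean formulas. We replace it by Razborov's approximation method [Raz], with a probabilistic closure operator in the style of Rossman [Ros]. We then play an adversary against the approximators, as in lifting arguments [RM, GGKS].

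Second, every vertex lies on a Hamiltonian path, so naming a vertex says nothing about the path. We therefore build the approximators from *partitions* of small vertex sets, ordered so that blocks never merge. A vertex then enters a bag only when it is close on the path to another bag vertex, and this is a rare event.

## 2. Two tools

The first tool is a robust sunflower lemma, proved as in [Ros].

**Lemma 4.** Let $1\le j\le w$, $Q\ge1$, $0<\varepsilon\le 1/2$ and $\kappa=4wQ\ln(1/\varepsilon)$. Let $\mathcal F$ be a family of more than $\kappa^j$ sets of size $j$. Then there is a set $C$ with $|C|<j$, contained in some member of $\mathcal F$, with the following property. Select each element outside $C$ independently with probability at least $1/Q$. With probability at least $1-\varepsilon$, some $T\in\mathcal F$ with $T\supseteq C$ has all of $T\setminus C$ selected.

*Proof.* Take a maximal set $C$ that is contained in more than $\kappa^{j-|C|}$ members of $\mathcal F$. The empty set qualifies and no set of size at least $j$ does, so $\ell=j-|C|\ge1$. Let $\mathcal G=\{T\setminus C: C\subseteq T\in\mathcal F\}$. Then $|\mathcal G|>\kappa^\ell$. By maximality, every set of size $i\ge1$ lies in at most $\kappa^{\ell-i}<|\mathcal G|\kappa^{-i}$ members of $\mathcal G$.

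We may assume that every selection probability equals $1/Q$. Janson's inequality [JLR, Theorem 2.14] says that no member of $\mathcal G$ is fully selected with probability at most $\exp(-\mu^2/(2\Delta))$. Here $\mu=|\mathcal G|Q^{-\ell}$, and $\Delta$ is the sum of $Q^{-|T\cup T'|}$ over ordered intersecting pairs $T,T'\in\mathcal G$, including equal pairs. Since $wQ/\kappa\le1$,
$$\Delta\le|\mathcal G|\sum_{i=1}^{\ell}\binom{\ell}{i}|\mathcal G|\kappa^{-i}Q^{-2\ell+i}
=\mu^2\big((1+Q/\kappa)^\ell-1\big)\le \mu^2\,\frac{2wQ}{\kappa}.$$
The failure probability is therefore at most $\exp(-\kappa/(4wQ))=\varepsilon$. ∎

The second tool is the usual balanced search in a tree, as in [Spi]. Its last assertion plays the role of the unique path to the root in [KN].

**Lemma 5.** For every formula with $S$ leaves there is a deterministic procedure that probes at most $3\log(2S)$ nodes, receives the answer "live" or "dead" to each probe, and outputs a node $\lambda$ such that:

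- $\lambda$ is the root or was reported live;
- every child of $\lambda$ was reported dead;
- $\lambda$ determines the list of probed nodes.

*Proof.* Maintain a connected set $N$ of nodes, initially the whole tree.

If $|N|\ge2$, walk down from the top of $N$, always entering a child with the largest subtree in $N$. Stop at the first node $h$ whose subtree in $N$ has size at most $3|N|/4$. Its parent's subtree has size $c>3|N|/4$, so $c\ge2$. The subtree of $h$ therefore has size at least $\lfloor c/2\rfloor\ge c/3>|N|/4$.

Probe $h$. If the answer is "live", replace $N$ by the subtree of $h$ in $N$. Otherwise delete that subtree from $N$. In either case $|N|$ drops to at most $3/4$ of its value. Stop when $N=\{\lambda\}$.

Throughout, the top of $N$ is the root or was reported live. Also, every child of a node of $N$ either lies in $N$ or was reported dead. Finally, the two answers to a probe leave disjoint sets, so $\lambda$ determines all the answers and hence all the probes. ∎

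## 3. Approximating gates by families of partitions

Sections 3–5 prove Theorem 2. Let $n$ be large, and let $F$ be a formula as in that theorem, with $S$ leaves. Since $F$ is not constant, we may assume that all its leaves are variables. Put
$$w=\lceil\log^2 n\rceil,\qquad \varepsilon=\frac{1}{8\cdot 2^w n^{2w}},\qquad \kappa=8w\ln(1/\varepsilon),\qquad r=w^2\kappa,\qquad R=8w^2r .$$
Each of $w,\kappa,r,R$ is $(\log n)^{O(1)}$. We may assume $S\le2^w$, since otherwise there is nothing to prove. In this section, probabilities are over a uniform $y\in\{0,1\}^n$.

### Patterns

A *pattern* $\pi$ is a partition of a set $W(\pi)\subseteq[n]$ with $|W(\pi)|\le w$. The empty pattern $\varnothing$ is allowed. The number $M$ of patterns satisfies $M\le(w+1)(nw)^w\le n^{2w}$.

Write $\pi\preceq\tau$ if $W(\pi)\subseteq W(\tau)$ and the restriction of $\tau$ to $W(\pi)$ equals $\pi$. Thus an extension may enlarge blocks and add blocks, but it never merges blocks.

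Let $E_\pi$ be the event that $y$ is constant on each block of $\pi$. Different blocks may receive the same colour. If $\pi\preceq\tau$, then $E_\tau\subseteq E_\pi$. For a family $A$ of patterns, put $E(A)=\bigcup_{\pi\in A}E_\pi$.

Call $A$ *closed* if it contains every pattern $\pi$ with $\Pr[E_\pi\setminus E(A)]\le\varepsilon$. Three facts follow directly from the definition.

- If $A$ is closed, $\pi\in A$ and $\pi\preceq\tau$, then $\tau\in A$.
- The intersection of two closed families is closed.
- Every family $A$ is contained in a closed family $\mathrm{cl}(A)$ with $\Pr[E(\mathrm{cl}(A))\setminus E(A)]\le M\varepsilon$. To obtain it, add violating patterns one at a time. Each addition increases the probability of the union by at most $\varepsilon$.

### Approximators

Assign a closed family $A_g$ to each node $g$ of $F$ as follows.

- If $g$ is the variable for the pair $ab$, let $A_g=\mathrm{cl}(\{\pi_{ab}\})$, where $\pi_{ab}$ has the single block $\{a,b\}$.
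- If $g=h\vee h'$, let $A_g=\mathrm{cl}(A_h\cup A_{h'})$.
- If $g=h\wedge h'$, let $A_g=A_h\cap A_{h'}$.

**Lemma 6.** There is an exceptional set of $y$, of probability at most $M\varepsilon$ times the number of nodes, outside which $y\in E(A_g)$ implies $g(G_y)=1$ for every $g$. In particular, $\varnothing\notin A_{\rm root}$.

*Proof.* Take the union of the sets $E(\mathrm{cl}(A))\setminus E(A)$ over all closures in the construction. Outside this union the implication follows by induction on $g$. At AND gates we use $E(A_h\cap A_{h'})\subseteq E(A_h)\cap E(A_{h'})$.

The exceptional set has probability at most $2SM\varepsilon\le1/4$. If $\varnothing\in A_{\rm root}$, then $F(G_y)=1$ with probability at least $3/4$, contrary to the hypothesis. ∎

### Minimal extensions

Let $A$ be closed and $\pi\notin A$. A *minimal extension of $\pi$ in $A$* is a $\preceq$-minimal element $\tau$ of $\{\tau\in A:\pi\preceq\tau\}$. Its *new vertices* are the elements of $W(\tau)\setminus W(\pi)$. There is at least one.

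**Lemma 7.**

(a) No new vertex of a minimal extension forms a singleton block.

(b) For each $j\ge1$, at most $r^j$ minimal extensions of $\pi$ in $A$ have exactly $j$ new vertices.

*Proof.* (a) Deleting a singleton block does not change the event $E_\tau$. The smaller pattern would belong to $A$ by closedness, contradicting minimality.

(b) We reduce to Lemma 4 by a random partition, in the spirit of the matching sunflower lemma of [CGRSS]. Suppose there are more than $r^j$ such extensions.

List the new vertices of each extension as $t_1<\dots<t_j$. Its *shape* is the partition obtained by replacing each $t_i$ with a formal symbol $*_i$. There are at most $w^j$ shapes, because each symbol in turn joins an existing block or starts a new one.

Assign the vertices outside $W(\pi)$ independently and uniformly to classes $V_1,\dots,V_j$. A given extension has $t_i\in V_i$ for all $i$ with probability $j^{-j}\ge w^{-j}$. So we can fix the classes and a shape such that more than $r^j/w^{2j}=\kappa^j$ extensions have that shape and satisfy $t_i\in V_i$ for all $i$. Their sets of new vertices are distinct. Let $\mathcal F$ be the family of these sets.

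Apply Lemma 4 with $Q=2$ to obtain $C$. The extensions corresponding to sets $T\in\mathcal F$ with $T\supseteq C$ all have the same restriction $\sigma$ to $W(\pi)\cup C$. Indeed, they have the same shape, and the class of a vertex determines its symbol.

Condition on any colouring of $W(\sigma)$ that is constant on the blocks of $\sigma$. Distinct blocks of $\sigma$ lie in distinct blocks of the shape. We can therefore give each block of the shape one colour, consistently with the conditioning. Let $c_i$ be the colour of the block containing $*_i$.

Call $v\in V_i\setminus C$ *selected* if $y_v=c_i$. These events are independent and each has probability $1/2$. If $T\supseteq C$ and all of $T\setminus C$ is selected, then $y\in E_\tau\subseteq E(A)$, where $\tau$ is the extension corresponding to $T$.

By Lemma 4, $\Pr[E_\sigma\setminus E(A)]\le\varepsilon$. Hence $\sigma\in A$. But $\pi\preceq\sigma$, and $\sigma$ is a proper restriction of a minimal extension because $|C|<j$. This is a contradiction. ∎

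## 4. Extracting a leaf and a sequence of bags

Let $K=2^m$ be the largest power of two with $K\le n/(16w^5R^2)$, and put $p=4wK/n$. Then
$$m=\log n-O(\log\log n),\qquad Rw^2\sqrt p\le\tfrac12. \tag{1}$$

Fix a bijection $x:[n]\to[n]$, and put $d(u,v)=|x(u)-x(v)|$. Let $P_x$ be the Hamiltonian path whose edges are the pairs at distance 1.

Two distinct vertices are *near* if their distance is at most $wK$. A pattern is *short* if any two distinct vertices in the same block are near. Every restriction of a short pattern is short.

### The adversary

Let $s=(v_1,\dots,v_t)$ be a sequence of $t\le w$ distinct vertices. Define a pattern $\pi(s)$ by inserting the vertices in order, using this rule:

> If some earlier vertex is within distance $K$ of $v_i$, put $v_i$ in the block of a closest earlier vertex, breaking ties by vertex name. Otherwise start a new block.

Each block has diameter at most $(t-1)K$, so $\pi(s)$ is short. If $s$ is a prefix of $s'$, then $\pi(s)\preceq\pi(s')$.

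A *chain* in $s$ is a tuple $(a,u_1,\dots,u_m)$ of distinct vertices of $s$ with $d(a,u_i)\le2^i$ for all $i$. The next lemma is a quantitative form of the fact that a path has logarithmic tree-depth.

**Lemma 8.** If two vertices $a,b$ of $s$ have $d(a,b)=1$ and lie in different blocks of $\pi(s)$, then $s$ contains a chain.

*Proof.* Call a pair of vertices of $s$ a *gap* if the following hold:

- they lie in different blocks;
- no vertex strictly between them on $P_x$ was inserted before the later of the two.

The pair $\{a,b\}$ is a gap of length 1.

Let $\{u,u'\}$ be a gap of length $\ell\le K$, where $u$ was inserted later than $u'$. When $u$ was inserted, $u'$ was within distance $K$. So $u$ joined the block of a closest earlier vertex $u''$, and $d(u,u'')\le\ell$.

We have $u''\ne u'$, since their blocks differ. Also $u''$ does not lie between $u$ and $u'$, by the definition of a gap. Hence $u''$ and $u'$ lie on opposite sides of $u$.

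Both $u'$ and $u''$ were inserted before $u$. No vertex inserted before $u$ lies strictly between them, by the gap property and the choice of $u''$. Thus $\{u'',u'\}$ is a gap of length at most $2\ell$, and its interval strictly contains the interval of $\{u,u'\}$.

Apply this step $m$ times, starting from $\{a,b\}$. This is possible because the length before step $i$ is at most $2^{i-1}\le K$. Let $u_i$ be the new endpoint produced in step $i$. It lies outside all previous intervals. The new interval contains $a$ and has length at most $2^i$. ∎

### Live and dead nodes

Let $\pi$ be a short pattern. We say that a node $g$ is

- *dead at $\pi$* if $g(P_x)=0$ or $\pi\in A_g$;
- *live at $\pi$* if $g(P_x)=1$ and no short pattern $\tau\succeq\pi$ belongs to $A_g$.

A node may be neither. Both properties persist when $\pi$ is replaced by a short extension.

**A live gate cannot have two dead children.** If $g$ is a live OR gate, one of its children $h$ accepts $P_x$. If $h$ is dead, then $\pi\in A_h\subseteq A_g$. If $g$ is a live AND gate, both children accept $P_x$. If both are dead, then $\pi\in A_h\cap A_{h'}=A_g$. Either conclusion contradicts liveness, because $\pi$ itself is short.

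Call $x$ *good* if the root is live at $\varnothing$.

### The extraction

For good $x$, start with the empty sequence $s$ and run the procedure of Lemma 5. Answer a probe of a node $h$ as follows:

> While $h$ is neither live nor dead at $\pi(s)$, choose a short minimal extension $\tau$ of $\pi(s)$ in $A_h$. Append its new vertices to $s$ in increasing order; we call them a *bag*. Once $h$ is live or dead, report which.

Such a $\tau$ exists. If $h$ is neither live nor dead, then $\pi(s)\notin A_h$, and some short extension of $\pi(s)$ lies in $A_h$. One with the fewest vertices is a minimal extension, because restrictions of short patterns are short.

After a bag is appended, the vertex set of $s$ is $W(\tau)$, so $|s|\le w$. The new pattern $\pi(s)$ is set by the adversary's rule and need not equal $\tau$. Each iteration lengthens $s$, so the loop terminates.

Let $\lambda$ be the output node and $s$ the final sequence. By persistence, $\lambda$ is live at $\pi(s)$ and all its children are dead. So $\lambda$ is a leaf.

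**Lemma 9.** For every good $x$, the output $(\lambda,s)$ satisfies:

(i) every vertex of $s$ is near another vertex of $s$;

(ii) either $|s|\ge w-1$, or $s$ contains a chain.

Moreover:

(iii) for each leaf $\lambda$ and each $t$, at most $R^t$ sequences of length $t$ are output together with $\lambda$, as $x$ ranges over all good bijections.

*Proof.* (i) Each vertex was appended as a new vertex of a short minimal extension $\tau$. By Lemma 7(a), its block in $\tau$ contains another vertex. That vertex is near it and belongs to $s$.

(ii) Suppose $t=|s|\le w-2$. The leaf $\lambda$ accepts $P_x$, so it is the variable of a pair $ab$ with $d(a,b)=1$. If $a$ and $b$ both occur in $s$ and lie in different blocks, Lemma 8 gives a chain. Otherwise, define $\tau$ as follows:

- if both occur in the same block, let $\tau=\pi(s)$;
- if exactly one occurs, add the other to its block;
- if neither occurs, add $\{a,b\}$ as a new block.

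Then $\tau$ has at most $w$ vertices, and its blocks have diameter at most $tK+1\le wK$. So $\tau$ is a short extension of $\pi(s)$. It also extends $\pi_{ab}$, so $\tau\in A_\lambda$. This contradicts the liveness of $\lambda$.

(iii) The families $A_g$ do not depend on $x$. By Lemma 5, $\lambda$ determines a list of at most $3\log(2S)\le4w$ probed nodes.

To describe $s$, first give the sizes of its bags. There are at most $2^t$ choices. Then, for each bag in order, of size $j$ say, give:

- the probed node $h$, with at most $4w$ choices;
- the chosen minimal extension of the current pattern in $A_h$, with at most $r^j$ choices by Lemma 7(b);
- the block that the adversary assigns to each new vertex, with at most $w^j$ choices.

These data determine the next sequence and the next pattern without any further knowledge of $x$. There are at most $t$ bags, so the number of descriptions is at most $(2\cdot4w\cdot r\cdot w)^t=R^t$. ∎

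## 5. Counting: proof of Theorem 2

Now let $x$ be a uniformly random bijection. Then $P_x$ is a uniformly random Hamiltonian path.

**Lemma 10.** Fix a sequence $s$ of $t$ distinct vertices, where $1\le t\le w$. Let $\mathcal N$ be the event that every vertex of $s$ is near another vertex of $s$. Then
$$\Pr[\mathcal N]\le(w\sqrt p)^t,\qquad \Pr[\mathcal N\text{ and }s\text{ contains a chain}]\le(w^2\sqrt p)^t\,2^{-m(m-1)/2}.$$

*Proof.* Fix a forest on the vertices of $s$, with a distance bound $D_e$ on each edge $e$. All the bounds hold with probability at most $\prod_e(4D_e/n)$. To see this, root the forest and reveal positions with parents before children. Each child's position is uniform among at least $n-w\ge n/2$ unused positions, of which at most $2D_e$ are acceptable.

If $\mathcal N$ holds, the graph of near pairs in $s$ has no isolated vertex. So each of its maximal spanning forests has at least $t/2$ edges. There are at most $t^t\le w^t$ forests on $t$ labelled vertices. Each edge contributes a factor $4wK/n=p<1$. This proves the first bound.

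Suppose in addition that $(a,u_1,\dots,u_m)$ is a chain. Then $t\ge m+1$, so there are at most $t^{m+1}\le w^t$ choices for this tuple. The pairs $au_i$ are near and form a star. Extend this star to a maximal spanning forest of the graph of near pairs, for which there are at most $w^t$ choices.

The edge $au_i$ contributes a factor $4\cdot2^i/n\le p\,2^{i-m}$, and each other edge contributes $p$. The product is at most
$$p^{t/2}\prod_{i=1}^m2^{i-m}=p^{t/2}\,2^{-m(m-1)/2}.$$
A union bound gives the second claim. ∎

**Many bijections are good.** By Lemma 6, $\varnothing\notin A_{\rm root}$. If $F(P_x)=1$ and $x$ is not good, then some minimal extension of $\varnothing$ in $A_{\rm root}$ is short. By Lemma 7(a), its vertex set satisfies $\mathcal N$. By Lemma 7(b), Lemma 10 and (1), this has probability at most
$$\sum_{j\ge1}(rw\sqrt p)^j\le\sum_{j\ge1}16^{-j}<\tfrac14 .$$
Since $\Pr[F(P_x)=1]\ge1/2$, the bijection $x$ is good with probability at least $1/4$.

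**Each leaf serves few bijections.** Fix a leaf $\lambda$. Take a union bound over the sequences counted in Lemma 9(iii), and use Lemma 9(i), Lemma 9(ii) and Lemma 10. The probability that $x$ is good and yields $\lambda$ is at most
$$\sum_{t\ge1}(Rw^2\sqrt p)^t\,2^{-m(m-1)/2}+\sum_{t\ge w-1}(Rw\sqrt p)^t
\ \le\ 2^{-m(m-1)/2}+2^{2-w}\ \le\ 2\cdot2^{-m(m-1)/2}.$$
The last step uses $m\le\log n$ and $w\ge\log^2 n$.

Summing over the $S$ leaves gives $S\ge\frac18\,2^{m(m-1)/2}$. By (1), this proves Theorem 2. ∎

A formula for $\mathrm{CONN}_n$ satisfies the hypothesis of Theorem 2. A formula of size $S$ for any other function in Theorem 1 yields a formula of size at most $nS$ for $\mathrm{CONN}_n$. For the directed functions, identify the variables of opposite arcs. For $st$-connectivity, rename vertices and take the AND over all targets. This proves every lower bound in Theorem 1.

## 6. The matching upper bound

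It suffices to treat directed reachability from vertex 1 to vertex 2. The other functions follow by identifying variables and taking an AND over at most $n^2$ pairs, which adds $O(\log n)$ to the depth.

We use repeated squaring with sampled midpoints. The idea of sampling vertices to hit long paths is due to Ullman and Yannakakis [UY].

Let $q=\lceil\log n\rceil\ge4$. Define $\ell_0=1$ and $\ell_{i+1}=2\ell_i-\lfloor\ell_i/q\rfloor$. For $i\le q+2$,
$$\ell_i\ge(2-1/q)^i\ge2^i\Big(1-\frac{i}{2q}\Big)\ge2^{i-2}.$$
In particular $\ell_{q+2}\ge n$.

For $0\le i\le q+1$, form $Z_i\subseteq[n]$ by including each vertex independently with probability $\theta_i=\min(1,\,3q\ln n/\ell_i)$. For $u\ne v$, let $B_0(u,v)$ be the variable of the arc $uv$, and put
$$B_{i+1}(u,v)=B_i(u,v)\ \vee\bigvee_{z\in Z_i\setminus\{u,v\}}\big(B_i(u,z)\wedge B_i(z,v)\big).$$
The formula $B=B_{q+2}(1,2)$ accepts only graphs that have a path from 1 to 2.

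**Acceptance.** Fix a simple path $P$ from 1 to 2. Consider a subpath of length $\ell$, where $\ell_i<\ell\le\ell_{i+1}$. It has $2\ell_i-\ell+1\ge\ell_i/q$ interior vertices that split it into two pieces of length at most $\ell_i$. The set $Z_i$ misses all of these with probability at most $n^{-3}$.

There are at most $n^2$ subpaths, so with probability at least $1-1/n$ no such miss occurs. In that case, induction on $i$ shows that $B_i(u,v)$ accepts $P$ whenever $P$ has a subpath from $u$ to $v$ of length at most $\ell_i$. So $B$ accepts every graph containing $P$.

**Depth.** By Markov's inequality, with probability at least $3/4$ we have
$$|Z_i|\le4(q+2)n\theta_i=O(n2^{-i}\log^3n)\quad\text{for all }i.$$
Call such a sample *small*. For a small sample, the depth of $B$ is at most
$$\sum_{i=0}^{q+1}\big(\log n-i+O(\log\log n)\big)=\tfrac12\log^2n+O(\log n\log\log n).$$

**Covering all paths.** For each fixed $P$, a sample is small and accepts $P$ with probability at least $1/2$. Take $n^2$ independent samples. There are at most $n^n$ simple paths from 1 to 2, and $n^n2^{-n^2}<1$. So for some choice of samples, every path is accepted by a small sample.

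The OR of the formulas from the small samples computes reachability, and it adds $O(\log n)$ to the depth. This completes the proof of Theorem 1. ∎

## 7. Coloured subgraph isomorphism: proof of Theorem 3

Let $k=|V(H)|$. Implied constants in this section depend on $H$. Consider a monotone formula or circuit for $\mathrm{SUB}(H)$. We may assume that it has $O(n^k)$ nodes and no constants.

### Negative inputs

We use Tseitin's parity constraints [Tse]. Fix $v_0\in V(H)$. Let $\Sigma_v$ be the set of assignments of bits to the edges at $v$ whose sum is odd if $v=v_0$ and even otherwise.

Give each host vertex $(v,i)$ an independent uniform label $y(v,i)\in\Sigma_v$. For $uv\in E(H)$, let $G_y$ join $(u,i)$ and $(v,j)$ when their labels agree on the edge $uv$.

Then $\mathrm{SUB}(H)$ rejects $G_y$. In a copy of $H$, the sum of all label bits would be odd by the definition of the sets $\Sigma_v$. It would also be even, because each edge contributes the same bit twice.

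### Approximators

A pattern is now a partial labelling that uses at most one host vertex $(v,i)$ for each $v$. Patterns are ordered by extension, and $E_\pi$ is the event that $y$ extends $\pi$. There are $M=O(n^k)$ patterns, and each has $\Pr[E_\pi]\ge2^{-k^2}$.

Define closed families and approximators as in Section 3, with $\varepsilon=n^{-2k-1}$. At an input node, take the closure of the family of labellings of its two endpoints that agree on that edge. The proof of the first assertion of Lemma 6 applies unchanged, to circuits as well as formulas. The exceptional set has probability $O(1/n)<2^{-k^2}$. Since every $G_y$ is rejected, $A_{\rm root}$ contains no pattern at all.

Each closed family has $O(\log^kn)$ minimal members. To see this, group the nonempty minimal members by the set $J\subseteq V(H)$ they use and by their labels $(z_v)_{v\in J}$. There are $O(1)$ groups. Apply Lemma 4 with $w=k$ and $Q=2^k$, so that $\kappa=O(\log n)$, and call $(v,i)$ selected when $y(v,i)=z_v$. A group with more than $\kappa^{|J|}$ members would force a proper restriction of one member into the family, contradicting minimality.

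Let $\Lambda_g$ be the set of host vertices occurring in minimal members of $A_g$. If $g$ is an input node, add its two endpoints. Then $|\Lambda_g|=O(\log^kn)$.

Fix $x\in[n]^{V(H)}$. Let $H_x$ be the graph consisting of the corresponding copy of $H$ and no other edges. Put
$$U_g=\{v:(v,x_v)\in\Lambda_g\}.$$
For $z\in\prod_v\Sigma_v$, let $(x,z)$ be the pattern that gives $(v,x_v)$ the label $z_v$. Call $g$ *live for $z$* if $g(H_x)=1$ and $(x,z)\notin A_g$. Otherwise call it *dead*. The definitions give four facts:

1. Whether $g$ is live depends only on the labels $z_v$ with $v\in U_g$.
2. The root is live for every $z$.
3. A live gate has a live child.
4. A live input node corresponds to an edge $uv$ with $u,v\in U_g$, and $z_u$ and $z_v$ disagree on $uv$.

### The adversary

The adversary keeps an assignment $\alpha\in\{0,1\}^{E(H)}$ that satisfies the parity condition at every vertex except one, called the *defect*. Initially $\alpha=0$ and the defect is $v_0$.

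Flipping $\alpha$ along a path that starts at the defect moves the defect to the other end. It does not change the bits at any vertex off the path. At every vertex other than the defect, $\alpha$ supplies a valid label, and these labels never disagree on an edge.

### Formulas

Run the procedure of Lemma 5. To answer a probe of $h$, ask the adversary for all labels on $U_h$ that are not yet known. At the end, also ask for those on $U_\lambda$. By facts 1–4, the output $\lambda$ is a live leaf, and two of the answers disagree on an edge.

We claim that the adversary can avoid a disagreement for the first $\mathrm{td}(H)-1$ questions. After $i$ questions it maintains two conditions:

- all answers agree with $\alpha$;
- the defect lies in a component $\Gamma$ of the subgraph induced by the unasked vertices, with $\mathrm{td}(\Gamma)\ge\mathrm{td}(H)-i$.

Suppose $v$ is asked next and $i+1<\mathrm{td}(H)$. If $v\notin\Gamma$, the adversary answers from $\alpha$. If $v\in\Gamma$, then $\mathrm{td}(\Gamma)\ge2$, so $\Gamma-v$ has a component of tree-depth at least $\mathrm{td}(\Gamma)-1$. The adversary moves the defect into that component along a path in $\Gamma$, and then answers from $\alpha$. This proves the claim. Later questions are answered arbitrarily.

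Hence at least $\mathrm{td}(H)$ vertices are asked. So for every $x$ there is a leaf $\lambda$ such that at least $\mathrm{td}(H)$ vertices of $H_x$ lie in $\bigcup_h\Lambda_h$, where $h$ ranges over $\lambda$ and the probed nodes.

This union depends only on $\lambda$ and has size $O(\log^{k+1}n)$. A given leaf therefore serves at most a fraction $O\big((\log^{k+1}n/n)^{\mathrm{td}(H)}\big)$ of all $x$. The formula bound follows.

### Circuits

By the theorem of Seymour and Thomas [ST], $H$ has a *haven* of order $\mathrm{tw}(H)+1$. This assigns to each set $X$ of at most $\mathrm{tw}(H)$ vertices a component $\beta(X)$ of $H-X$, such that $X\subseteq X'$ implies $\beta(X')\subseteq\beta(X)$.

Let $U_g^+$ be the union of $U_g$ and the sets $U_h$ for the children $h$ of $g$. Suppose that $|U_g^+|\le\mathrm{tw}(H)$ for every $g$.

We walk down from the root, maintaining that the defect lies in $\beta(U_g)$ and that the current node $g$ is live for the labels $\alpha$ supplies on $U_g$. At the root this can be arranged by fact 2, because $H$ is connected.

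At a gate $g$, move the defect into $\beta(U_g^+)$ along a path in $\beta(U_g)$. The labels on $U_g$ do not change, and $\alpha$ now supplies valid labels on all of $U_g^+$. By facts 1 and 3, some child $h$ is live for these labels. The defect lies in $\beta(U_g^+)\subseteq\beta(U_h)$, so we can move to $h$.

The walk ends at a live input node whose two labels both come from $\alpha$. This contradicts fact 4.

So for every $x$, some node $g$ has $|U_g^+|\ge\mathrm{tw}(H)+1$. A given node has this property for at most a fraction $O\big((\log^kn/n)^{\mathrm{tw}(H)+1}\big)$ of all $x$. The circuit bound follows. ∎
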